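# Effective Vanishing via Sen Theory and Applications to Shimura Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tongmu He proved that the completed cohomology of a Shimura variety of dimension $d$ vanishes in degrees $q>d$. We prove a form of this theorem at finite level that is uniform in the level and in the prime. Every class of degree $q>d$ and level $N$ with coefficients in $\mathbb Z/M^{q-d}$ dies at level $cMN$, where $c$ is independent of $M$ and $N$. For all but finitely many $p$, classes modulo $p$ die already at level $pN$. We deduce this from a theorem on $p$-adic local systems with injective geometric Sen morphism, in which the exponent $q-d$ is optimal.

## 1. Introduction

**1.1.** Let $(G,X)$ be a Shimura datum. For a neat compact open subgroup $K\subseteq G(\mathbb A_f)$, let $\mathrm{Sh}_K$ be the associated complex Shimura variety, and let $d$ be its dimension. Calegari and Emerton [CE] conjectured that completed cohomology vanishes above degree $d$. Scholze [Sch] proved the compactly supported version for data of Hodge type. Shen [She] and Hansen–Johansson [HJ] extended his method to abelian and pre-abelian type. Building on work of Pan [Pan], Rodríguez Camargo [RC2] treated all data after inverting $p$. The general integral statement is due to He.

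**Theorem 1.2** ([He, 11.3]). *For every prime $p$, tame level $K^p$, $q>d$ and $k\ge1$, we have $\operatorname{colim}_{K_p}H^q(\mathrm{Sh}_{K^pK_p},\mathbb Z/p^k)=0$.*

**1.3.** Thus every class of degree $q>d$ dies somewhere in the tower, and we ask where. Esnault [Es, §5] raised the analogous question for the $p$-power tower over projective space. For fixed $p$ and $K^p$, finiteness of cohomology provides some bound, but it gives no control as $p$ and $K^p$ vary. Later work, such as [LP] below the middle degree and [Par] on perfectoidness, concerns the infinite level. We know of no earlier uniform bound.

Fix $K$ and a lattice in $\operatorname{Lie}G^{\rm ad}$ whose profinite completion is $K$-stable. Let $K(N)\subseteq K$ be the subgroup acting trivially on this lattice modulo $N$.

**Theorem 1.4** (see 8.4). *There are integers $c_p\ge0$, equal to zero for all but finitely many primes $p$, with the following property. Let $M,N\ge1$ and $q>d$, and put $M^+=M\prod_{p\mid M}p^{c_p}$. Then the pullback*
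$$H^q(\mathrm{Sh}_{K(N)},\mathbb Z/M^{q-d})\longrightarrow H^q(\mathrm{Sh}_{K(M^+N)},\mathbb Z/M^{q-d})$$
*is zero.*

Taking $N=1$ and $M$ a power of $p$ recovers Theorem 1.2. For almost all $p$, the whole tower in that theorem can be replaced by a single step.

**Corollary 1.5.** *For all but finitely many $p$, the map $H^q(\mathrm{Sh}_{K(N)},\mathbb F_p)\to H^q(\mathrm{Sh}_{K(pN)},\mathbb F_p)$ is zero for all $N\geq1$ and $q>d$.*

**1.6.** As in [He], the result comes from a general criterion. Let $F$ be a complete discretely valued extension of $\mathbb Q_p$ with perfect residue field, and let $C$ be its completed algebraic closure. Let $Y$ be a proper smooth $F$-scheme of pure dimension $d$, with a strict normal crossings divisor $D$. Let $\mathbb L$ be a $\mathbb Z_p$-local system of rank $r$ on $Y^\circ=Y\setminus D$.

For a finite étale cover $Z\to Y^\circ_C$, let $Z_n\to Z$ be the frame bundle of $\mathbb L/p^n$. We call $Z$ *auxiliary of rank $\le r'$* if it is a finite fibre product of frame bundles of local systems of free $\mathbb Z/\ell^k$-modules of rank $\le r'$, each defined on $Y^\circ$ over $F$. The primes $\ell\ne p$, the exponents $k$ and the number of factors are arbitrary.

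**Theorem 1.7** (see 6.2 and 7.5). *Assume that the geometric Sen morphism of $\mathbb L$ is injective at every point.*

1. *For every $r'$ there is an integer $c\geq 0$ such that*
$$H^q(Z_n,\mathbb Z/p^{m(q-d)})\longrightarrow H^q(Z_{n+m+c},\mathbb Z/p^{m(q-d)})$$
*is zero for all auxiliary $Z$ of rank $\le r'$ and all $n\ge0$, $m\ge1$, $q>d$.*
2. *There is a number $p_0(d,r,h)$ with the following property. If $p>p_0(d,r,h)$, if $\mathbb L$ has good reduction of height $h$, and if $Z$ is any unramified cover (see 7.1), then this map is zero with $c=0$.*

**1.8.** The proof uses neither Theorem 1.2 nor the perfectoidness of the tower. It has four steps.

1. We move points of $Y$ along small polydiscs, called tubes. All auxiliary covers split on tubes of one fixed radius (3.5).
2. On a tube, a layer of the tower consists of Kummer covers, whose logarithmic derivatives approximate the Sen operators (5.3). Hence $d$ of the Kummer generators are coordinates.
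3. A computation in these coordinates shows that a sheaf of polynomial functions on the monodromy group is nearly acyclic modulo $p$ (5.5). It follows that cohomology above degree $d$ is killed by polynomial functions of controlled degree (5.2).
4. A class of degree $q$ therefore comes from degree $d$ through $q-d$ connecting maps. Each of them gains a factor $p$ at each step of the tower (6.1).

The acyclicity in step 3 is an integral counterpart of that of locally analytic functions in [Pan] and [RC1]. Our coefficient modules are modelled on the function spaces of [JN] and [BR]. Measuring ramification by tubes follows Fontaine and Abbes–Saito, and Lemma 3.4(2) is a form of Dwork's transfer principle.

**1.9.** The exponent $q-d$ is optimal in Theorem 1.7 (see 6.3). We do not determine the best exponent for Shimura varieties, a problem which involves Leopoldt's conjecture (see 8.5). The constants $c_p$ are not explicit, and we prove nothing about non-Hermitian locally symmetric spaces.

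Section 3 studies tubes and Section 4 the coefficient modules. Sections 5 and 6 prove Theorem 1.7(1), and Section 7 proves Theorem 1.7(2). Section 8 treats Shimura varieties.

## 2. Notation and Conventions

**2.1.** We keep the notation of 1.6 until Section 8. We normalize $|p|=p^{-1}$, fix compatible rational powers of $\varpi=p^\flat$, and write $p^e=(\varpi^e)^\sharp$. We fix roots of unity and put $\Gamma=\mathbb Z_p(1)^d=\mathbb Z_p^d$. Statements about $\mathcal O_C$-modules are meant in the almost sense. Constants implied by $O(\cdot)$ depend only on $d$, except in Section 7.

**2.2.** Let $Y_n$ be the finite Kummer étale cover of $Y_C^{\rm ad}$ extending the frame bundle of $\mathbb L/p^n$. Let $\mathbb I$ be the direct image of $\mathbb Z_p$ from $Z$. For $n\ge1$ put $\mathcal G_n=1+p^nM_r(\mathbb Z_p)$. Representations of $\mathcal G_n$ define sheaves on $Z_n$ and $Y_n$.

A *chart* is an affinoid open $U\subseteq Y^{\rm ad}_C$ with an étale map $(T_1,\dots,T_d)$ to the unit polydisc, subject to two conditions. The divisor $D$ is given by $T_1\cdots T_d=0$, and the cover $U_\infty$ obtained by adjoining all roots of the $T_l$ is affinoid perfectoid. Charts form a basis of the topology.

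We use the following facts from [DLLZ1, §§4.2, 4.6, 5.3, 5.4, 6.2].

* A finite local system $\mathbb V$ on the interior of $Y_n$ extends to the Kummer étale site, with the same cohomology. If $p^k\mathbb V=0$, then $H^q(Y_n,\mathbb V)\otimes\mathcal O_C=H^q(Y_n,\mathbb V\otimes\mathcal O^+)$. This is the primitive comparison theorem.
* Finite Kummer étale covers of a chart $U$ become étale over $U_\infty$.

We also use almost purity. On an affinoid perfectoid space, an $\mathcal O^+/p^e$-module that becomes free on a finite étale cover is acyclic, and its sections commute with base change. Pro-finite étale covers are faithfully flat on $\mathcal O^+/p^e$.

For such a module $\mathcal F$ on a chart, $H^*(U,\mathcal F)$ is therefore a direct summand of $H^*(\Gamma,\mathcal F(U_\infty))$. It is the part fixed by the prime-to-$p$ factor of the Galois group.

**2.3.** Let $\widetilde U\to U_\infty$ be the frame torsor of $\mathbb L$. Consider a basis of $(\mathbb L\otimes\widehat{\mathcal O})(U_\infty)$ on which each $\gamma\in p^n\Gamma$ acts by $\exp(\sum\gamma_l\Theta_l)$, where the $\Theta_l$ are commuting $p^n\Gamma$-invariant matrices. Its matrix $P\in\mathrm{GL}_r(\widehat{\mathcal O}(\widetilde U))$ in the tautological frame is a *period matrix of level $n$*. It satisfies
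$$(g,\gamma)P=g^{-1}P\exp\Big(\sum\gamma_l\Theta_l\Big),\qquad g\in \mathrm{GL}_r(\mathbb Z_p),\ \gamma\in p^n\Gamma.\tag{2.3.1}$$

Period matrices exist on small charts for $n$ large. The matrices $\theta_l=P\Theta_lP^{-1}$ are the values on $T_l\,\partial/\partial T_l$ of the geometric Sen morphism, which is independent of all choices ([RC1, 2.4.4, 3.3.2]; see also [He, 10.2]).

We index matrix entries by $u\in\{1,\dots,r\}^2$. For a set $J$ of $d$ indices, put $\Delta_J=\det(\theta_{l,u})_{l,\,u\in J}$. Injectivity of the Sen morphism at every point means that the $\Delta_J$ have no common zero.

## 3. Local Systems along Tubes

We introduce tubes and show that all auxiliary covers of bounded rank split on tubes of a fixed radius (see 3.5).

**3.1.** For rational $e>0$, let $B_e\subseteq\mathbb G_m^d$ be the polydisc $|y_l-1|\le|p|^e$. Its preimage $\widetilde B_e$ in $\lim_{y\mapsto y^p}\mathbb G_m^d$ is an affinoid perfectoid group. It contains $\Gamma$ and is a $\Gamma$-torsor over $B_e$.

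Put $e(0)=e$ and $e(j+1)=\max(e(j)-1,\,e(j)/p)$. The preimage of $B_e$ under the $p^j$-th power map is $\mu_{p^j}^d\cdot B_{e(j)}$, and
$$e(j)\le p^{e+2-j}.\tag{3.1.1}$$

**Lemma 3.2.** *Let $e<1$. The map $\widehat\bigoplus_a\mathcal O^+(B_e)\,y^a\to\mathcal O^+(\widetilde B_e)$, where $a\in(\mathbb Z[1/p]\cap[0,1))^d$, is injective, and its cokernel is killed by $p^{de}$. In particular, there is a $\Gamma$-invariant linear form $\mathcal O^+(\widetilde B_e)\to\mathcal O_C$ sending $1$ to $p^{de}$.*

*Proof.* We may assume $d=1$. The tilt of $\widetilde B_e$ is the perfectoid unit disc with coordinate $z=(y^\flat-1)/\varpi^e$. So the elements $(z^\alpha)^\sharp$, for $\alpha\in\mathbb N[1/p]$, form an orthonormal basis. Write $\alpha=m+j/p^k$ with $0\le j<p^k$. Modulo $p^{1-e}$,
$$(z^\alpha)^\sharp\equiv p^{-ej/p^k}\Big(\frac{y-1}{p^e}\Big)^m(y^{1/p^k}-1)^j .$$
Hence the right-hand sides also form an orthonormal basis. Without the factors $p^{-ej/p^k}$, they form an orthonormal basis of the source. For the linear form, multiply by $p^{de}$, project to $a=0$, and evaluate at $y=1$. ∎

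**3.3.** Let $U$ be a chart. For $e$ large, the series $\sum_\alpha(y-1)^\alpha\binom{T\partial/\partial T}{\alpha}$ converges. It defines an action of $B_e$ on $U$ which lifts $T\mapsto yT$ and is trivial on the reduction of $U$. We only consider values of $e$ for which this holds. Then $\widetilde B_e$ acts on $U_\infty$ by $T^a\mapsto y^aT^a$, extending the action of $\Gamma$.

Let $\mathbb V$ be a finite Kummer étale local system on $U$, and let $S\to U_\infty$ be a morphism from an affinoid perfectoid space. The pullback of $\mathbb V$ along the action map $S\times\widetilde B_e\to U_\infty$ is $\Gamma$-equivariant, so it descends to $S\times B_e$. When $S$ is a geometric point of rank one, we call $S\times B_e$ the *$e$-tube* through it.

**Lemma 3.4.** *Let $S\to U_\infty$ be a pro-finite étale cover with a trivialization of $\mathbb V$.*

1. *For $e$ large, $\mathbb V$ is constant on all $e$-tubes. Whenever it is so, the trivialization extends uniquely to $S\times B_e$.*
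2. *If $\mathbb V$ is constant on the $e$-tubes through the points above the Shilov boundary of $U$, then it is constant on all $e'$-tubes for $e'>e$.*
3. *An abelian cover of exponent $p^n$ of an $e$-tube splits on the $(e+n+2)$-tube with the same centre.*

*Proof.* (1) A section of a finite étale cover over $S\times\{1\}$, or over a fibre of the projection to $S$, extends to a neighbourhood. The first case gives the first assertion, by quasi-compactness. The second gives extensions locally on $S$. These are unique because the fibres are connected, so they glue.

(2) Take a power-bounded function on the corresponding cover of $S\times B_e$, and expand it in powers of $y-1$ along a section over $S\times\{1\}$. The coefficients $a_\alpha\in\mathcal O(S)$ satisfy $|a_\alpha|\le p^{e|\alpha|}$ above the Shilov boundary. Since $S$ is a limit of finite covers of $U$, they satisfy this bound everywhere. So the expansions converge on $S\times B_{e'}$, and the section extends.

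(3) The cover is generated by $p^n$-th roots of units $f$ with $f(1)=1$. On the smaller tube we have $|f-1|\le|p|^{n+2}$, so these roots exist. ∎

**Proposition 3.5.** *Let $U$ be a chart defined over $F$, and let $r'\ge1$. There is an $e$ such that all auxiliary covers of rank $\le r'$ are constant on all $e$-tubes.*

*Proof.* By 3.4(2), it suffices to treat a Shilov point of the affinoid over $F$. Its completed residue field $L$ is discretely valued, and the derivations $T_l\,\partial/\partial T_l$ are bounded on $L$. So for a large integer $e_0$, the action defines a homomorphism
$$\tau:L\to L\langle(y-1)/p^{e_0}\rangle\qquad\text{with}\qquad|\tau f-f|\le|pf|.$$
The local system on the tube is the pullback along $\tau$ of a representation of $\mathrm{Gal}_L$. Consider one representation, of rank $\le r'$ over $\mathbb Z/\ell^k$. All constants below are independent of it.

By Hensel's lemma, tame extensions of $L$ split on the tube. So the monodromy group of the tube is a $p$-group, and it embeds in $\mathrm{GL}_{r'}(\overline{\mathbb F}_\ell)$. Representations of $p$-groups in characteristic $\ell$ are monomial. Hence this group has an abelian normal subgroup of index at most $p^{r'}$.

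By 3.4(3), the monodromy is abelian on the tube with $e_1=e_0+3r'$. There the representation over $\overline{\mathbb F}_\ell$ is a sum of at most $r'$ characters, which are permuted by $\mathrm{Gal}_L$.

Take one of these characters, of order $p^m$. Let $f$ be a Kummer generator for it, written as a power series in $z=(y-1)/p^{e_1}$ with constant term $1$. Let $\chi$ be the cyclotomic character. For $\sigma$ in a subgroup of $\mathrm{Gal}_L$ of index $s\le r'$, we have $\sigma f\equiv f^{\chi(\sigma)}$ modulo $p^m$-th powers of units. Each coefficient $a$ of $d\log f$ therefore satisfies $\sigma a\equiv\chi(\sigma)a\pmod{p^m}$.

Suppose that $|a|\ge|p|^{m-c}$ with $c>0$. The product $a'$ of the conjugates of $a$ under a set of coset representatives then satisfies
$$|\sigma a'-\chi(\sigma)^sa'|\le|p|^c|a'|\qquad(\sigma\in\mathrm{Gal}_L).$$
We claim that this bounds $c$ in terms of $L$ and $r'$. To see it, enlarge $L$ so that its residue field is perfect and $L_\infty=L(\mu_{p^\infty})$ is a totally ramified $\mathbb Z_p$-extension, with generator $\gamma$. By [Ax], $a'$ lies within $|p|^{c-2}|a'|$ of $L_\infty$. By [Ta, §3.1, Prop. 7], the operator $\gamma-\chi(\gamma)^s$ has a bounded inverse on $\widehat L_\infty$. The claim follows.

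Thus $d\log f\equiv0\pmod{p^{m-c}}$ for a constant $c$. For $|z|\le|p|^{c+2}$ we get $|p^{-m}\log f|\le|p|^2$, so $f$ is a $p^m$-th power there. Hence all the characters are trivial on the $(e_1+c+2)$-tube. ∎

## 4. Polynomial Functions on Congruence Subgroups

We define the coefficient modules and bound their cohomology in the model case of a polydisc (see 4.4).

**4.1.** Fix $n\ge1$ and write elements of $\mathcal G_n$ as $1+p^nx$. The group acts on functions of $x$ by the right translations $x\mapsto x+x'+p^nxx'$.

Let $\mathcal P_a$ be the $\mathbb Z_p$-span of the $\binom x\alpha$ with $|\alpha|\le a$. It consists of all $\mathbb Z_p$-valued polynomials of degree $\le a$. The group law is affine in each variable, so $\mathcal P_a$ is a representation and a coalgebra. Put
$$\mathcal Q_a=\sum_{m\ge0}p^m\mathcal P_{a(m+1)}.$$

Let $w=(w_u)$ be rational weights in $(0,1]$, and let $b\ge2$ be an integer. Put $\Lambda=\mathbb Z_p[t^{1/N}]$, where $N$ is a common denominator of all weights in use. Let $\mathcal R^w$ be the free $\Lambda[p/t^b]$-module with basis $t^{w\cdot\alpha}\binom x\alpha$. It is graded by the exponent of $t$. Let $X_u$ be the operator that lowers the index $\alpha_u$ of a basis element by one, and kills the element if $\alpha_u=0$.

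**Lemma 4.2.** *If $p^nw_u\ge2$ for all $u$, then $\mathcal R^w$ is stable under $\mathcal G_n$. On $\mathcal R^w/t$, the element $1+p^nx'$ acts by $\prod_u(1+t^{w_u}X_u)^{x'_u}$.*

*Proof.* The generating series of the basis is $\Phi(x,\tau)=\prod_u(1+t^{w_u}\tau_u)^{x_u}$. We have
$$\Phi(x+x'+p^nxx',\tau)=\Phi(x',\tau)\,\Phi(x,\tau').$$
Here $1+t^{w_u}\tau_u'$ is the product of $1+t^{w_u}\tau_u$ with $\mathbb Z_p$-powers of the series $(1+t^{w_v}\tau_v)^{p^n}$. These series have constant term $1$ and are congruent to $1$ modulo $t^2$ over $\Lambda[p/t^b]$. So $\tau'$ has coefficients in this ring, has no constant term, and is congruent to $\tau$ modulo $t$. ∎

**Lemma 4.3.** *Let $\mathsf M$ be an $\mathcal O_C/p$-module with a smooth linear action of $\Gamma$. If $p^\epsilon$ kills $H^{>0}(p^j\Gamma,\mathsf M)$ for some $j$, then $p^{(2d)^d\epsilon}$ kills $H^{>0}(\Gamma,\mathsf M)$.*

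*Proof.* Pass from $p^j\Gamma$ to $\Gamma$ in $d$ steps $\Gamma'\subseteq\Gamma''$ with cyclic quotient $Q$. Suppose that $p^\epsilon$ kills $H^{>0}(\Gamma',\mathsf M)$. By the Hochschild–Serre spectral sequence, $p^{d\epsilon}$ kills the kernel and cokernel of $H^a(Q,\mathsf M^{\Gamma'})\to H^a(\Gamma'',\mathsf M)$.

The target vanishes for $a>d$. The source is periodic in $a>0$, so it is killed by $p^{d\epsilon}$ for all $a>0$. Hence $p^{2d\epsilon}$ kills $H^{>0}(\Gamma'',\mathsf M)$. ∎

**Lemma 4.4.** *Let $0<\lambda'\le\lambda\le1$. Let $E$ be the free $\mathcal O_C/p^\lambda$-module with basis indexed by $\mathbb N^d$, on which $\gamma\in\Gamma$ acts by $\prod_l(1+p^{\lambda'}X_l)^{\gamma_l}$. Regard $E$ as a local system on $S\times B_e$, where $S$ is affinoid perfectoid. If $e(j)<1$, then $H^{>0}(S\times B_e,E\otimes\mathcal O^+)$ is killed by $p^{O(e(j)+p^j\lambda')}$.*

*Proof.* This is the $\Gamma$-cohomology of $E\otimes\mathcal O^+(S\times\widetilde B_e)$. By 4.3, we may restrict to $p^j\Gamma$. As a $p^j\Gamma$-space, $\widetilde B_e$ is a finite union of copies of $\widetilde B_{e(j)}$. By 3.2, we may replace its ring of functions by a direct sum of characters, at the cost of $p^{de(j)}$.

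Put $\pi=p^{p^j\lambda'}$. The Koszul complex for one character is a tensor product of $d$ two-term complexes, with differentials
$$\phi=(\zeta-1)+\zeta\pi X^{p^j},$$
where $\zeta$ is a root of unity.

There is a linear map $\psi$ with $\phi\psi=\pi$. Indeed, if $|\zeta-1|\ge|\pi|$, then $\phi$ is $\zeta-1$ times an automorphism, because $X$ is locally nilpotent. Otherwise, precompose $\phi$ with the operator raising the index by $p^j$. The result is $\zeta\pi$ times a unipotent automorphism.

So multiplication by $\pi^d$ on the Koszul complex is homotopic to a map that vanishes in positive degrees. This remains true after tensoring with $\mathcal O^+(S)$. ∎

## 5. Killing Cohomology by Polynomial Functions

We prove the main technical result (see 5.2). Its hypothesis is quantitative, so that it applies both deep in the tower and at the first level.

**Definition 5.1.** Let $n\ge1$ and let $\delta>1/(p-1)$ be rational. The pair $(\mathbb L,Z)$ is *$(n,\delta)$-bounded* if $Y^{\rm ad}_C$ has a formal model $\mathfrak Y$ covered by affine opens whose generic fibres $U$ are charts with the following properties:

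* (a) $B_{n+\delta}$ acts on $U$ as in 3.3.
* (b) $\mathbb L/p^n$ and $Z$ are constant on all $(n+\delta)$-tubes.
* (c) There is a period matrix of level $n$ with $|P|,|P^{-1}|,|\Theta_l|\le p^\delta$ and $\max_J|\Delta_J|\ge p^{-\delta}$ at every point.

**Theorem 5.2.** *There is an integer $A$, depending only on $d$, with the following property. Let $(\mathbb L,Z)$ be $(n,\delta)$-bounded, and assume one of the following:*

* (i) *$n\ge A(\delta+1)$, in which case put $\beta=Ap^n$;*
* (ii) *$n=1$ and $A\delta\le1$, in which case put $\beta=A$.*

*Then $H^q(Z_n,\mathcal Q_a/p^k)\to H^q(Z_n,\mathcal Q_{\beta a}/p^k)$ is zero for all $q>d$ and all integers $a,k\ge1$.*

In both cases $n\ge A\delta$, and we take $A$ large whenever necessary. We let $\widetilde B_\delta$ act on $U_\infty$ through $y\mapsto y^{p^n}$. This map identifies $B_\delta$ with $B_{n+\delta}$.

Let $S\to\widetilde U$ be a pro-finite étale cover that splits $Z$. By 3.4(1), $Z$ splits on $S\times B_\delta$, and the tautological frame of $\mathbb L/p^n$ extends to $S\times B_\delta$. The lifts of this frame form a $\mathcal G_n$-torsor. Its pullback to $S\times\widetilde B_\delta$ maps to $\widetilde U$, and we regard $P$ and $\theta_l$ as functions on it. Each homomorphism $x_u:\mathcal G_n\to\mathbb Z/p^n$ gives a cyclic cover of $S\times B_\delta$, trivialized along $y=1$.

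**Lemma 5.3.** *This cover is the Kummer cover of a unit $f_u$ equal to $1$ along $y=1$, and*
$$y_l\,\partial\log f_u/\partial y_l\equiv\theta_{l,u}\pmod{p^{n-O(\delta)}}.$$

*Proof.* Put $z=(y-1)/p^\delta$. Kummer theory gives a $p^n$-torsion line bundle over $\mathcal O(S)\langle z\rangle$. The Picard group of the perfectoid ring $\mathcal O(S)\langle z^{1/p^\infty}\rangle$ has no $p$-torsion [BS, 9.7], so the bundle has a generator over this ring.

Project that generator to the integral powers of $z$. The result is still a generator, as we can check over each geometric point of $S$. There the bundle is free, and a series is a unit exactly when its constant term strictly dominates the other coefficients. This proves the first assertion.

The congruence can also be checked over a geometric point of $S$. Let $R$ be the ring of power-bounded functions on $B_\delta$ over that point. By [BMS, 8.3, 8.17], the maps
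$$R/p^n\to H^0(B_\delta,\mathcal O^+/p^n),\qquad\Omega^1_R/p^n\to H^1(B_\delta,\mathcal O^+/p^n)$$
have kernel and cokernel killed by $p^{O(\delta)}$. The second map sends $d\log f$ to the Kummer class of $f$.

Write $\approx$ for congruence modulo $p^{n-O(\delta)}$. By (2.3.1), an element $\sigma=(1+p^nx,\gamma)$ of $\mathcal G_n\times\Gamma$ satisfies
$$p^{-n}(\sigma P-P)\approx-xP+\sum\gamma_lP\Theta_l .$$
In particular $\sigma P\approx P$ and $\sigma\theta_l\approx\theta_l$. So there are matrices $P^0\approx P$ and $\theta^0_l\approx\theta_l$ over $R[1/p]$. The matrix $Q=p^{-n}(P(P^0)^{-1}-1)$ is bounded by $p^{O(\delta)}$, and
$$\sigma Q-Q\approx-x+\sum\gamma_l\theta^0_l .$$
Now $x_u$ is the Kummer class of $f_u$, and $\gamma_l$ is that of $y_l$. Hence $d\log f_u\approx\sum_l\theta^0_{l,u}\,d\log y_l$. ∎

**5.4.** The span of the $\theta_l$ defines a map from $\widetilde U$ to the Grassmannian $\mathrm{Gr}$ of $d$-planes in $M_r$. Its specialization is invariant under the Galois group of $\widetilde U$ over $Y_n$, and it does not depend on the chart. We obtain a spectral map
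$$\mathrm{sp}:|Y_n|\longrightarrow|\mathfrak Y_s\times\mathrm{Gr}_s|,$$
where the subscript denotes the special fibre.

Let $\mathcal T$ be the closure of the image. The valuation rings at points of $Y_n$ have residual transcendence degree $\le d$ over $\mathcal O_C$, and this persists in completed algebraic extensions. So each point of the image has closure of dimension $\le d$. The image is pro-constructible, so $\mathcal T$ consists of specializations of such points. Thus $\mathcal T$ is a Noetherian space of dimension $\le d$.

Let $\mathfrak U$ be one of the given affine opens of $\mathfrak Y$. A *basic open of index $J$* is the preimage $V\subseteq Y_n$ of a principal open of $\mathfrak U_s\times\{\Delta_J\ne0\}$. Its preimage in $\widetilde U$ is rational, and so comes from a rational subset at finite level over $U_\infty$. Hence $V_\infty=V\times_UU_\infty$ is a quotient of an affinoid perfectoid space by a finite group. It is therefore affinoid perfectoid [KL, §3.3].

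Using $t\mapsto[\varpi]$, define sheaves on the pro-Kummer étale site of $Y_n$ by
$$\mathcal F^w_\mu=\mathbb I\otimes(\mathcal R^w/t^\mu)\otimes_\Lambda\mathbb A_{\inf}.$$

**Proposition 5.5.** *There are numbers $e_1,e_2=O(\delta)$ with the following property. Let $V$ be a basic open of index $J$, and let $2p^{-n}\le\lambda'\le\lambda\le1$. Put $w_u=\lambda'$ for $u\in J$ and $w_u=\lambda$ otherwise. If $e_1(j)<1$ and $e_2(s)<1$, then $H^{>0}(V,\mathcal F^w_\lambda)$ is killed by $p^\epsilon$, where*
$$\epsilon=O\big(e_2(s)+p^{ds}(e_1(j)+p^j\lambda')\big).$$

*Proof.* By 4.2, $\mathcal F^w_\lambda$ is a direct sum of copies of $\mathcal F=\mathbb I\otimes E\otimes\mathcal O^+$. Here $E$ is the module of 4.4, on which $\mathcal G_n$ acts through $(x_u)_{u\in J}$ modulo $p^n$. Put $\mathsf M=\mathcal F(V_\infty)$.

By 5.3, the $\theta_l$ are congruent modulo $p^{n-O(\delta)}$ to power series in $(y-1)/p^\delta$ with coefficients bounded by $p^\delta$. So for some $e_0=O(\delta)$, all the minors vary by less than $p^{-2\delta}$ along $B_{e_0}$. Together with 5.1(a) and (c), this shows that $\mathrm{sp}$ is constant along $B_{e_0}$. The action of $\widetilde B_{e_0}$ lifts to $Y_n\times_YU_\infty$ by 3.4(1), and it therefore preserves $V_\infty$.

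Replace $S$ by the preimage of $V$. By 5.3, the Jacobian matrix of $(f_u)_{u\in J}$ at $y=1$ has an inverse bounded by $p^{O(\delta)}$. The coefficient of $(y-1)^\alpha$ in $f_u$ is bounded by $p^{\delta|\alpha|}$. The inverse function theorem gives $e_1,e_2=O(\delta)$ and an open subset
$$S\times B_{e_2}\subseteq\mathcal N\subseteq S\times B_{e_0}$$
which $(f_u)_{u\in J}$ maps isomorphically onto $S\times B_{e_1}$.

On $\mathcal N$, the sheaf $\mathbb I$ is constant and $E$ is the local system of 4.4. So $H^{>0}(\mathcal N,\mathcal F)$ is killed by $p^{\epsilon_1}$, where $\epsilon_1=O(e_1(j)+p^j\lambda')$.

Let $\mathcal N_s\to\mathcal N$ be the cover obtained by adjoining $p^s$-th roots of the $y_l$. The regular representation of its Galois group over $\mathbb F_p$ is a successive extension of $p^{ds}$ trivial representations. Hence $p^{p^{ds}\epsilon_1}$ kills $H^{>0}(\mathcal N_s,\mathcal F)$.

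Put $B=B_{e_2(s)}$, and let $\widetilde B$ act on $V_\infty$ through the $p^{n+s}$-th power. Consider the pullbacks
$$H^*(p^{n+s}\Gamma,\mathsf M)\longrightarrow H^*(V_\infty\times B,\mathcal F)\longrightarrow H^*(S\times B,\mathcal F).$$
Their composite factors through $H^*(\mathcal N_s,\mathcal F)$. The second map is a faithfully flat base change, so it is injective.

To study the first map, use the automorphism $(v,y)\mapsto(yv,y)$ of $V_\infty\times\widetilde B$. It identifies the middle group with $H^*(\Gamma,\mathsf M\otimes\mathcal O^+(\widetilde B))$, taken for the diagonal action. The first map is then induced by $m\mapsto m\otimes1$. By the linear form of 3.2, its kernel is killed by $p^{de_2(s)}$.

Thus $H^{>0}(p^{n+s}\Gamma,\mathsf M)$ is killed by $p^{de_2(s)+p^{ds}\epsilon_1}$. We conclude by 4.3 and 2.2. ∎

**5.6.** *Proof of Theorem 5.2.* We choose $1=\lambda_0>\dots>\lambda_{d+1}\ge2p^{-n}$ so that 5.5 applies to each pair $(\lambda,\lambda')=(\lambda_m,\lambda_{m+1})$ with $\epsilon<\lambda/2$.

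In case (ii), take $j=s=0$. Then $\epsilon=O(\delta+\lambda')$, so a geometric sequence depending only on $d$ works. The lower bound holds because $p>1/\delta\geq A$.

In case (i), use (3.1.1) to choose first $s$, then $j$, and then $\lambda'$. This gives $\log_p(1/\lambda')=O(1+\delta+\log_p(1/\lambda))$. Hence $\lambda_{d+1}\ge p^{-O(1+\delta)}\ge2p^{-n}$.

In both cases, $\beta\ge2(d+3)/\lambda_{d+1}$ once $A$ is large.

Let $V$ and $w$ be as in 5.5. The complex $\mathcal C=R\lim_\mu R\Gamma(V,\mathcal F^w_\mu)$ is derived $t$-complete, and its reduction modulo $t^\mu$ is $R\Gamma(V,\mathcal F^w_\mu)$. Let $H$ be one of its cohomology groups in positive degree. By 5.5, $t^\epsilon H\subseteq t^\lambda H=t^{\lambda-\epsilon}(t^\epsilon H)$. The module $t^\epsilon H$ is derived complete, so it vanishes by Nakayama's lemma. Therefore $t^{2\epsilon}$, and hence $t$, kills $H^{>0}(V,\mathcal F^w_\mu)$ for every $\mu$.

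Write $\mathcal R^\lambda$ and $\mathcal F^\lambda_\mu$ when all weights equal $\lambda$. We have $\mathcal R^\lambda\subseteq\mathcal R^w\subseteq\mathcal R^{\lambda'}$. So $t$ kills the map
$$R^{>0}\mathrm{sp}_*\mathcal F^{\lambda_m}_\mu\longrightarrow R^{>0}\mathrm{sp}_*\mathcal F^{\lambda_{m+1}}_\mu .$$
Since $\dim\mathcal T\le d<q$, the Leray filtration on $H^q$ has at most $d+1$ graded pieces, all coming from higher direct images. Hence $t^{d+1}$ kills the map $H^q(Y_n,\mathcal F^1_\mu)\to H^q(Y_n,\mathcal F^{\lambda_{d+1}}_\mu)$.

The modules $\mathcal R^\lambda/t^\mu$ are unions of finite representations. By dévissage, the primitive comparison theorem gives
$$H^q(Y_n,\mathcal F^\lambda_\mu)=H^q(Z_n,\mathcal R^\lambda/t^\mu)\otimes_\Lambda A_{\inf}$$
in the almost sense. Moreover $A_{\inf}$ is faithfully flat over $\mathbb Z_p[[t^{1/N}]]$. So $t^{d+2}$ kills the map
$$H^q(Z_n,\mathcal R^1/t^\mu)\longrightarrow H^q(Z_n,\mathcal R^{\lambda_{d+1}}/t^\mu).$$

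Finally, put $a'=(d+3)a$, $b=2a'$ and $\mu=kb$. The part of $\mathcal R^\lambda$ of degree $\rho$ is spanned by the $p^m\binom x\alpha$ with $m\geq0$ and $\lambda|\alpha|\le\rho+bm$. If $0\le\rho<b$, the corresponding part of $\mathcal R^\lambda/t^{kb}$ is its reduction modulo $p^k$.

The part of $\mathcal R^1$ of degree $a'$ contains $\mathcal Q_a$. The part of $\mathcal R^{\lambda_{d+1}}$ of degree $a'+d+2<b$ is contained in $\mathcal Q_{\beta a}$. Multiplication by $t^{d+2}$ is the inclusion between these two parts. The theorem follows. ∎

## 6. The Rate of Vanishing

We convert Theorem 5.2 into a bound on the level (see 6.2). From now on $q=d+i$ with $1\le i\le d$, since cohomology vanishes above degree $2d$.

**Lemma 6.1.** *Put $k=mi$. Let $\mathcal C_0\to\dots\to\mathcal C_i\to C(\mathcal G_n,\mathbb Z/p^k)$ be maps of coalgebras that are free over $\mathbb Z/p^k$, and let $n\le n'\le n''$. Assume that:*

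* *each map $\mathcal C_j\to\mathcal C_{j+1}$ is zero on $H^{>d}(Z_n,-)$;*
* *the representation $C(\mathcal G_n/\mathcal G_{n'},\mathbb Z/p^k)$ is a $\mathcal C_0$-comodule;*
* *$f(g)\equiv f(1)\pmod{p^m}$ for all $f\in\mathcal C_i$ and $g\in\mathcal G_{n''}$.*

*Then $H^q(Z_{n'},\mathbb Z/p^k)\to H^q(Z_{n''},\mathbb Z/p^k)$ is zero.*

*Proof.* Let $N_0$ be the given comodule. Starting from a $\mathcal C_j$-comodule $N_j$, the coaction defines an exact sequence of $\mathcal C_{j+1}$-comodules
$$0\to N_j\to N_j^{\rm triv}\otimes\mathcal C_{j+1}\to N_{j+1}\to0.$$
The counit splits it as a sequence of modules, so all terms are free. The first map factors through $N_j^{\rm triv}\otimes\mathcal C_j$, so it is zero on $H^{>d}$. Hence the composite of the $i$ connecting maps
$$H^d(Z_n,N_i)\longrightarrow H^q(Z_n,N_0)=H^q(Z_{n'},\mathbb Z/p^k)$$
is surjective.

The group $\mathcal G_{n''}$ acts trivially on all these modules modulo $p^m$, so the splittings are equivariant modulo $p^m$. On $Z_{n''}$, each connecting map therefore sends classes coming from $p^aN_{j+1}$ to classes coming from $p^{a+m}N_j$. Thus the composite vanishes on $Z_{n''}$.

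It follows that $H^q(Z_n,N_0)\to H^q(Z_{n''},N_0)$ is zero. Composing with evaluation at $1$ gives the map in the statement. ∎

**6.2.** *Proof of Theorem 1.7(1).* After a finite extension of $F$, cover $Y$ by finitely many charts that are defined over $F$ and carry period matrices. By Raynaud's theory, we may refine this cover by rational subsets so that it comes from an affine cover of a formal model.

By quasi-compactness, 5.1(c) holds with a fixed $\delta$ for all large $n$. Condition 5.1(a) holds for large $n$. By 3.5, so does the condition on $Z$, uniformly in $Z$.

By 3.4(1), $\mathbb L/p$ is constant on $e$-tubes for some $e$. The group $\mathcal G_n/\mathcal G_{2n}$ is abelian of exponent $p^n$. By 3.4(3) and induction, $\mathbb L/p^{2^j}$ is constant on $(e+2^j+2j)$-tubes. Hence $(\mathbb L,Z)$ is $(2^j,2j+\delta_0)$-bounded for all large $j$, with $\delta_0$ fixed. So case (i) of 5.2 applies, with $n$ and $\beta$ independent of $Z$.

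Let $\mathcal A_j$ be the span of the functions $\prod_u\lfloor\alpha_u/p^j\rfloor!\,\binom x\alpha$. By Amice's theorem [Am], its completion consists of the functions that are given on each ball $x_0+p^jx'$ by a series in $\mathbb Z_p\langle x'\rangle$. Therefore:

* $\mathcal A_j/p^k$ is a coalgebra;
* $C(\mathcal G_n/\mathcal G_{n+j},\mathbb Z/p^k)$ is a comodule over it;
* $f(g)\equiv f(1)\pmod{p^m}$ for $f\in\mathcal A_j$ and $g\in\mathcal G_{n+j+m}$.

The valuation of $\prod_u\lfloor\alpha_u/p^j\rfloor!$ lies between $\max_u\lfloor\alpha_u/p^{j+1}\rfloor$ and $|\alpha|/p^j$. Choose $c'$ with $p^{c'}>\beta r^2p$. Then
$$\mathcal A_j\subseteq\mathcal Q_{r^2p^{j+1}}\subseteq\mathcal Q_{\beta r^2p^{j+1}}\subseteq\mathcal A_{j+c'}.$$
Apply 6.1 to $\mathcal A_j,\mathcal A_{j+c'},\dots,\mathcal A_{j+ic'}$ modulo $p^{mi}$. It shows that classes on $Z_{n+j}$ die on $Z_{n+j+m+ic'}$, for every $j\ge0$. Classes of level below $n$ are first pulled back to $Z_n$. So $c=n+dc'$ works. ∎

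**Remark 6.3.** The exponent is optimal. Take an elliptic curve over $F$ with complex multiplication, defined over $F$, by a maximal order in which $p$ splits. Its Tate module is a sum of two Galois-stable lines. The Hodge–Tate map to $H^0(\Omega^1)$ is surjective, so one of the two corresponding $\mathbb Z_p$-torsors has nonzero Sen morphism.

Regard this torsor as a local system of rank two. Let $Y$ be the $d$-th power of the curve, and let $\mathbb L$ be the sum of the $d$ pullbacks. On connected components, $Y_{n+m}\to Y_n$ acts on $H^1$ with elementary divisors $1$ and $p^m$, each repeated $d$ times. So its action on $H^q$ has an elementary divisor equal to $p^{m(q-d)}$.

## 7. Primes of Good Reduction

We remove the constant $c$ at large primes of good reduction (see 7.5). In this section, implied constants may depend on $d$, $r$ and $h$, and $p$ is large in terms of these numbers.

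**Definition 7.1.** Suppose that $F$ is absolutely unramified, and that $(Y,D)$ extends to a proper smooth $\mathcal O_F$-scheme $\mathcal Y$ with a relative strict normal crossings divisor $\mathcal D$. We say that $\mathbb L$ has *good reduction of height $h$* if there is a graded logarithmic Higgs bundle $(\mathcal H,\vartheta)$ on $\mathcal Y$ with the following properties:

1. The map $\vartheta$ embeds the logarithmic tangent bundle as a subbundle of $\mathcal End(\mathcal H)$.
2. $\mathbb L$ is de Rham with unipotent monodromy along $D$, and $\mathcal H_F=\operatorname{gr}D_{\rm dR,log}(\mathbb L)$ in the sense of [DLLZ2].
3. Over a dense open subset of the formal completion of $\mathcal Y\setminus\mathcal D$, the local system $\mathbb L$ is attached to a Fontaine–Laffaille module $\mathcal M$ with weights in $[0,h]$, and the lattices $\operatorname{gr}\mathcal M$ and $\mathcal H$ coincide.

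We call $Z$ *unramified* if it extends to a finite étale cover of $(\mathcal Y\setminus\mathcal D)_{\mathcal O_C}$.

Assume from now on that $\mathbb L$ has good reduction and that $Z$ is unramified. We use charts coming from affine opens of $\mathcal Y$ that are étale over $\mathbb A^d$ and on which $\mathcal H$ has a homogeneous basis. By Abhyankar's lemma, $Z$ extends to a finite étale cover of such an open after adjoining prime-to-$p$ roots of the $T_l$.

**Lemma 7.2.** *The pair $(\mathbb L,Z)$ is $(1,\delta)$-bounded with $\delta=O(1/p)$. Moreover, on $\widetilde U$ there is a matrix $\theta_0$, bounded by $p^{O(1/p)}$, such that*
$$(g,\gamma)\theta_0=g^{-1}\Big(\theta_0+\sum\gamma_l\theta_l\Big)g$$
*for all $g\in\mathrm{GL}_r(\mathbb Z_p)$ and $\gamma\in\widehat{\mathbb Z}^d$. Here the $\gamma_l$ are the coordinates of the image of $\gamma$ in $\Gamma$.*

*Proof.* Condition 5.1(a) and the condition on $Z$ follow from the choice of charts.

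By the de Rham comparison [DLLZ2, §§3.2–3.4], a homogeneous basis of $\mathcal H$ gives a period matrix $P$. Formula (2.3.1) holds for all $\gamma$, with $\Theta_l=\pm\vartheta(T_l\,\partial/\partial T_l)$. Put $\theta_0=PHP^{-1}$, where $H$ is the grading operator with the sign for which $[\Theta_l,H]=\Theta_l$. This gives the displayed formula.

By 7.1(1), all the bounds follow once $|P^{\pm1}|\le p^{O(1/p)}$. It remains to prove this bound and the condition on $\mathbb L/p$. Both can be checked above the Shilov boundary, by the maximum principle and 3.4(2). So we may shrink $U$ to assume that $\mathcal M$ is defined and that the $T_l$ are units.

Let $\overline R$ be the ring of integral functions on the completed universal cover of $U$. Let $q_1,\dots,q_r\in[0,h]$ be the degrees of the basis. Faltings [Fa, II, proofs of Theorems 2.4 and 2.6] identifies $\mathbb L^\vee/p$ with the set of solutions in $(\overline R^\flat)^r$ of
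$$v_j^p=\sum_ka_{jk}\varpi^{q_k}v_k.\tag{7.2.1}$$
The invertible matrix $(a_{jk})$ lifts, up to signs, the image of the divided Frobenius matrix under the map $\mathcal O_{\mathcal Y}/p\to\overline R^\flat/\varpi^p$ given by $T\mapsto T^\flat$. Every solution modulo $\varpi^{h+1}$ is congruent modulo $\varpi$ to a unique exact solution.

The solution attached to a homomorphism $\mathcal M\to A_{\rm cris}$ is obtained by dividing its $j$-th coordinate by $\xi^{q_j}$, where $\xi=[\varpi]-p$. The matrix $P$ is obtained by dividing by $(\log[\varepsilon])^{q_j}$ instead. So multiply the $j$-th column of $P$ by the image of $(\log[\varepsilon]/\xi)^{q_j}$, which has absolute value $|p|^{q_j/(p-1)}$. The resulting matrix $P'$ is integral, and its rows reduce modulo $p$ to a basis of solutions.

The determinant $\mathsf d$ of a basis of solutions satisfies $|\mathsf d|^{p-1}=|\varpi|^{\sum q_j}$. Hence $|\det P'|\ge|p|^{rh/(p-1)}$, which gives the bound on $P^{\pm1}$.

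Now let $(h+1)/p\le\delta<1$. Along a $(1+\delta)$-tube, $T^\flat$ is multiplied by $(y^\flat)^p$ with $y\in\widetilde B_\delta$. This factor is congruent to $1$ modulo $\varpi^{h+1}$. So the system (7.2.1) is constant modulo $\varpi^{h+1}$, and $P'$ is constant modulo $p$. Any $g$ in the monodromy group of the tube therefore satisfies $(g^{-1}-1)P'\equiv0$ modulo $p$. By the bound on $P'^{-1}$, this forces $g\equiv1$ modulo $p$. ∎

A similar comparison of crystalline and étale norms appears in [PST].

**Proposition 7.3.** *For $n\ge1$, the map $H^q(Z_n,\mathbb Z/p^i)\to H^q(Z_{n+1},\mathbb Z/p^i)$ is zero.*

*Proof.* By 7.2, case (ii) of 5.2 applies to $\mathcal G_1$. We have $\mathcal P_a\subseteq\mathcal Q_a$, and every element of $\mathcal Q_{Aa}$ is congruent modulo $p^i$ to an element of $\mathcal P_{Aia}$. So $\mathcal P_a/p^i\to\mathcal P_{Aia}/p^i$ is zero on $H^{>d}(Z_1,-)$.

Functions modulo $p^i$ on $\mathcal G_1/\mathcal G_n$ are killed by the $ip^{n-1}$-th power of each difference operator. Hence they lie in $\mathcal P_{a_0}/p^i$, where $a_0=r^2ip^{n-1}$.

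Put $a_j=(Ai)^ja_0$. For $p$ large we have $a_i<p^n$. By Lucas' theorem, functions in $\mathcal P_{a_i}$ are then constant modulo $p$ on $\mathcal G_{n+1}$. Apply 6.1 with $\mathcal C_j=\mathcal P_{a_j}/p^i$ and $m=1$. ∎

The first step of the tower is not a $p$-cover and needs a separate argument. It uses the décalage construction of Berthelot–Ogus.

**Proposition 7.4.** *The map $H^q(Z,\mathbb Z/p^i)\to H^q(Z_1,\mathbb Z/p^i)$ is zero.*

*Proof.* The Higgs–Tate extension of $\mathcal Y$ [AGT, II.10] is the sheaf of affine functions on the torsor of logarithmic liftings to $\mathbb A_{\inf}/\xi^2$. For any $\epsilon\ge1/(p-1)$, a rescaling of it gives an extension
$$0\to\widehat{\mathcal O}^+\to\mathcal E\to\Omega^1_{\mathcal Y}(\log\mathcal D)\otimes\widehat{\mathcal O}^+\to0 .$$
Over $U_\infty$ it has a basis $1,W_1,\dots,W_d$ with $\gamma W_l=W_l+p^\epsilon\gamma_l$.

Let $V\subseteq Y_1$ be a basic open of index $J$. On its preimage in $\widetilde U$, solve the equations $\theta_{0,u}=\sum_lz_l\theta_{l,u}$ for $u\in J$. By 7.2, we have $|z_l|\le p^{O(1/p)}$, and $(g,\gamma)z_l\equiv z_l+\gamma_l$ modulo $p^{1-O(1/p)}$ for $g\in\mathcal G_1$. So for a suitable $\epsilon=O(1/p)$, the sections $W_l-p^\epsilon z_l$ are integral and invariant modulo $p$. They split $\mathcal E/p$ over $V$. We fix such an $\epsilon$.

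For $j<p$, let $\mathcal K_j$ be the Poincaré complex
$$\operatorname{Sym}^j\mathcal E\to\operatorname{Sym}^{j-1}\mathcal E\otimes\Omega^1\to\cdots$$
tensored with $\mathbb I/p^i$. It is a resolution of $\mathcal K_0=\mathbb I\otimes\mathcal O^+/p^i$. Over each $V$, the Euler vector field of the splitting contracts the augmented complex modulo $p$.

*Lifting the class.* Let $\nu$ be the projection from the Kummer étale site of $Y^{\rm ad}_C$ to the special fibre $\mathcal Y_s$. We claim that for $j=O(1)$, the map $\mathcal K_j\to\mathcal K_{j+1}$ is killed by $p^{O(1/p)}$ on $R^{>0}\nu_*$ of each term.

Since $Z$ is unramified, $\mathcal K_0(U_\infty)$ is a direct sum of eigenspaces for finite order characters of $\Gamma$. The contribution of a nontrivial character is killed by $(\zeta_p-1)^{j+1}$. For the trivial character, polynomials in $W$ agree with integer-valued polynomials on $\Gamma$ up to $p^{O(\epsilon)}$. A cocycle of positive degree with values in such polynomials of degree $\le j$ is a coboundary in those of degree $\le j+1$. This proves the claim.

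The degree $q$ cohomology of the cone of $\nu_*\mathcal K_j\to R\nu_*\mathcal K_j$ is functorially filtered, with $O(1)$ graded pieces coming from these higher direct images. Applying the claim $O(1)$ times, we find $j=O(1)$ with the following property. For every $x\in H^q(Z,\mathbb Z/p^i)$, the class $p^{O(1/p)}x$ comes from $H^q(\mathcal Y_s,\nu_*\mathcal K_j)$. Its pullback to $Y_1$ then comes from $H^q(\mathcal T,\mathrm{sp}_*\mathcal K_j)$.

*Vanishing on $Y_1$.* Let $I^\bullet(-)$ be $\mathrm{sp}_*$ of the Godement resolution on the Kummer étale site of $Y_1$. Each $I^a$ is exact. For a flat $\mathbb Z/p^i$-sheaf $\mathcal F$, put
$$\eta^a(\mathcal F)=\{s\in p^aI^a(\mathcal F):ds\in p^{a+1}I^{a+1}(\mathcal F)\}.$$
This subcomplex contains $\mathrm{sp}_*\mathcal F$ and vanishes in degrees $\ge i$.

For $a<i$, the sheaf $\eta^a(\mathcal F)$ is an extension of the sheaf of $a$-cocycles of $I^\bullet(\mathcal F/p)$ by $I^a(p^{a+1}\mathcal F)$. Both functors preserve the exactness of the augmented complex $0\to\mathcal K_0\to\mathcal K_j$. For the first, this is because the complex is locally on $\mathcal T$ contractible modulo $p$.

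Hence $\operatorname{Tot}\eta^\bullet(\mathcal K_j)$ is quasi-isomorphic to $\eta^\bullet(\mathcal K_0)$, which lies in degrees $<i$. Its hypercohomology on $\mathcal T$ vanishes in degree $q=d+i$. The map $\mathrm{sp}_*\mathcal K_j\to R\mathrm{sp}_*\mathcal K_j$ factors through this complex.

Therefore $p^{O(1/p)}x=0$ in $H^q(Z_1,\mathbb Z/p^i)\otimes\mathcal O_C$. The exponent is less than $1$ for $p$ large, so the pullback of $x$ is zero. ∎

**7.5.** *Proof of Theorem 1.7(2).* Take a class with coefficients in $\mathbb Z/p^{mi}$. By 7.3 and 7.4, its reduction modulo $p^i$ dies after one step. The class then comes from $p^i\mathbb Z/p^{mi}\mathbb Z\cong\mathbb Z/p^{(m-1)i}$, and we conclude by induction on $m$. ∎

## 8. Applications to Shimura Varieties

We verify the hypotheses of Theorem 1.7 for the adjoint local systems and deduce Theorem 1.4 (see 8.4).

**8.1.** Let $Y^\circ$ be the canonical model of $\mathrm{Sh}_K$ over a sufficiently large number field. Let $Y$ be a smooth projective toroidal compactification with strict normal crossings boundary. The lattice of 1.3 defines $\mathbb Z_\ell$-local systems $\mathbb L_\ell$ of rank $r=\dim G^{\rm ad}$ on $Y^\circ$. We use two known results.

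First, the geometric Sen morphism of the tower at $p$ is locally split injective on $Y$ ([RC2, 5.2.5], quoted in [He, 11.2]). It takes values in the Lie algebra of the derived group, on which the adjoint representation is faithful. So the Sen morphism of $\mathbb L_p$ is injective at every point.

Second, $\mathbb L_p$ is de Rham with unipotent boundary monodromy. The filtered connection $D_{\rm dR,log}(\mathbb L_p)$ is the canonical extension $\mathcal V$ of the adjoint automorphic bundle, compatibly with Lie brackets [DLLZ2, §5.3]. The graded Lie algebra $\operatorname{gr}\mathcal V$ lies in degrees $-1,0,1$. The Kodaira–Spencer map identifies the logarithmic tangent bundle with $\operatorname{gr}^{-1}\mathcal V$, and the Higgs field is the bracket.

The following known result is needed only to show that almost all $c_p$ vanish.

**Theorem 8.2.** *Suppose that $G$ is adjoint and $\mathbb Q$-simple, and spread out $(Y,D)$ to $(\mathcal Y,\mathcal D)$. The following hold at all places above all but finitely many primes $p$.*

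1. *For every $\ell\ne p$, the local system $\mathbb L_\ell$ extends to $\mathcal Y\setminus\mathcal D$.*
2. *Over the formal completion of $\mathcal Y\setminus\mathcal D$, the local system $\mathbb L_p$ is attached to a Fontaine–Laffaille module $\mathcal M$. Its Kodaira–Spencer map embeds the tangent bundle as a subbundle of $\mathcal End(\operatorname{gr}\mathcal M)$.*

For abelian type this is due to Kisin [Ki] and Lovering [Lo]. In the other cases the real rank is at least two, and (1) is [KP, Thm. 1.3]. The module in (2) is then provided by [PST, §5] and its appendix by Esnault and Groechenig. Its versality is given by the description of the complete local rings in [BST, §7]; see also [MY]. Any spreading out agrees with the canonical model at almost all places [BST, Thm. 1.3].

**Lemma 8.3.** *Let $(G,X)$ be arbitrary and let $K$ be sufficiently small. For a suitable $Y$ and almost all $p$, a Tate twist of $\mathbb L_p$ has good reduction of height $2$. Moreover, the frame bundles of all $\mathbb L_\ell/\ell^k$ with $\ell\ne p$ are unramified.*

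*Proof.* The variety $\mathrm{Sh}_K$ is finite étale over a product of Shimura varieties for the simple factors of $G^{\rm ad}$. For compatible cone decompositions, this map extends to a log étale map of compactifications, which spreads out. The conditions of 7.1 are stable under products and under pullback by such maps. So we may assume that $G$ is adjoint and $\mathbb Q$-simple.

The second assertion is then 8.2(1). If $G_{\mathbb R}$ has a compact factor, then $D$ is empty, and we take $\mathcal H=\operatorname{gr}\mathcal M$.

Otherwise, let $\mathcal H$ be a spreading out of $\operatorname{gr}\mathcal V$. For large $p$, its Killing form is perfect and $\mathcal H^0=[\mathcal H^{-1},\mathcal H^1]$. Perfectness implies that $\mathrm{ad}:\mathcal H\to\mathcal End(\mathcal H)$ is split injective, which gives 7.1(1). Condition 7.1(2) was recalled in 8.1.

The Fontaine–Laffaille functor is fully faithful and compatible with tensor products and duals in its range. So $\operatorname{gr}\mathcal M$ is also a Lie lattice with perfect Killing form. In particular, $\operatorname{gr}^{-1}\mathcal M$ is saturated in $\mathcal End(\operatorname{gr}\mathcal M)$. By 8.2(2), it equals the tangent bundle $\mathcal H^{-1}$.

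By duality, $\operatorname{gr}^1\mathcal M=\mathcal H^1$. Taking brackets gives $\mathcal H\subseteq\operatorname{gr}\mathcal M$. Both lattices are self-dual, so they coincide. This is 7.1(3). ∎

**8.4.** *Proof of Theorem 1.4.* Fix $p$ and write $N=p^nN'$ with $p\nmid N'$. Let $Z$ be the fibre product of the frame bundles of the $\mathbb L_\ell/N'$ for $\ell\mid N'$. It is auxiliary of rank $r$. The space $Z_n$ is a disjoint union of copies of $\mathrm{Sh}_{K(N)}$, compatibly with the transition maps. Étale cohomology does not depend on the algebraically closed base field.

By 8.1 and Theorem 1.7(1), there is a $c_p$ such that
$$H^q(\mathrm{Sh}_{K(N)},\mathbb Z/p^{m(q-d)})\longrightarrow H^q(\mathrm{Sh}_{K(p^{m+c_p}N)},\mathbb Z/p^{m(q-d)})\tag{8.4.1}$$
is zero for all $N$, $m$ and $q>d$.

Choose a normal open subgroup $K'\subseteq K$ to which 8.3 applies. A Tate twist does not change the geometric covers. So Theorem 1.7(2) allows $c_p=0$ for $K'$ and almost all $p$. If $p\nmid[K:K']$, the pullback along $\mathrm{Sh}_{K'(N)}\to\mathrm{Sh}_{K(N)}$ is injective on cohomology with $p$-primary coefficients. Hence we can also take $c_p=0$ for $K$ and almost all $p$.

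Finally, for each $p\mid M$, the $p$-primary part of the map in Theorem 1.4 factors through (8.4.1) with $m=v_p(M)$. ∎

**Remark 8.5.** Consider a connected Hilbert modular variety of dimension $d\ge2$ with at least two cusps, and put $q=2d-1$. Its cohomology in degree $q$ surjects onto the top cohomology of the link of a cusp. At level $p^m$, the covering degree of this link has $p$-adic valuation $m(2d-1-\mathfrak d)$ up to a bounded error. Here $\mathfrak d$ is the Leopoldt defect of the totally real field. So replacing $q-d$ by $2(q-d)+1$ in Theorem 1.4 would prove Leopoldt's conjecture for totally real fields.
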